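# The Bloch–Ogus theorem for all henselian regular local rings

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let X be a regular Noetherian scheme, N an integer invertible on X, and 𝓕 = μ_N^{⊗j}. By Gabber's absolute purity theorem, row b of the coniveau spectral sequence is a complex

C(X,𝓕,b): ⊕_{x∈X⁽⁰⁾} H^b(k(x),𝓕) → ⊕_{x∈X⁽¹⁾} H^{b−1}(k(x),𝓕(−1)) → ⋯.

The Bloch–Ogus problem asks whether this complex is locally a resolution. We settle it for the Nisnevich topology.

**Theorem A.** Let A be any henselian regular local ring in which N is invertible. For all b and j, the augmented complex 0 → H^b_ét(A,𝓕) → C(A,𝓕,b) is exact.

In particular, every class of Frac A that is unramified in codimension one comes from A. For every finite-dimensional regular X over Z[1/N], the coniveau spectral sequence has E₂^{a,b} = H^a_Nis(X,𝓗^b), where 𝓗^b is the sheafification of H^b_ét(−,𝓕). For excellent X this gives Bloch's formula CH^n(X)/N ≅ H^n_Nis(X,𝓗^n(μ_N^{⊗n})).

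**Theorem B.** For every henselian regular local ring A containing 1/2, the Gersten–Witt complex resolves the Witt group W(A).

**Previous results.** Theorem A was known for rings containing a field (Bloch–Ogus, Gabber, Panin [BO, CHK, Pa]) and for rings smooth over a discrete valuation ring (Geisser, Schmidt–Strunk [Ge, SS]). For arbitrary ramified rings, Sakagaito proved it in dimension two [Sa]. Injectivity at the first term and purity in low degrees were also known.

Theorem B was known in dimension at most four [BW], in equal characteristic [BGPW], and for unramified rings [Ja]. Tursunbaev recently proved injectivity of W(A) → W(Frac A) for all regular semilocal domains containing 1/2 [Tu].

What is new here is exactness at every term, in every dimension, with arbitrary ramification. The K-theoretic analogue fails for ramified rings when the coefficients are not invertible [Fe]. We do not prove the statements for non-henselian local rings.

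Both theorems follow from a vanishing theorem, whose first part allows singularities.

**Theorem C.** Let X be of finite type over Z₍ₚ₎ with X[1/p] regular or empty. Let A be its henselization at a point of characteristic p, and let N be prime to p.

1. (MGL/N)^{i,n}(A) = 0 for n < i ≤ 2n−2.
2. If A is regular, the motivic cohomology (HZ/N)^{i,n}(A) vanishes for all i > n.

**Method.** We start from Skalit's strategy for K-theory [Sk]: work Nisnevich-locally, apply Quillen's normalization on equicharacteristic fibres, lift from the special fibre by henselianity, and finish with the limit argument of Popescu and Panin.

For ramified rings the special fibre is singular, so we cross its smooth strata one at a time. An Oka principle (§4) shows that a cobordism class vanishing on a divisor vanishes near it after enough P¹-suspensions. Quillen's normalization on the open stratum, together with the lifting of a line bundle from the divisor, removes the suspensions (§5). Sections 6–8 pass from cobordism to étale cohomology.

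## 2. Conventions

Fix a prime p, put V = Z₍ₚ₎, and let N be prime to p. Until §8, schemes are Noetherian, finite-dimensional V-schemes. We use the standard properties of the motivic stable homotopy category SH: six operations, localization, cdh descent, continuity, and detection of equivalences on residue fields [CD].

Let T be the Tate sphere. For E ∈ SH(V), let E(X) be its spectrum of sections over X, so that E^{i,n}(X) = π_{2n−i}(E∧T^n)(X). Put **F = MGL/N**. We use four standard facts.

* **(2.1)** For a field k, F^{i,n}(k) = 0 when i > n, and MGL^{0,0}(k) = Z.
* **(2.2)** The value of ε ∈ MGL^{0,0}(S) at points of S is locally constant, by étale realization. If it is prime to N, then ε acts invertibly on F over S. The analogue holds for HZ₍ℓ₎, ℓ ≠ p.
* **(2.3)** By the Schubert stratification, MGL is a filtered colimit of finite iterated extensions of the spheres T^w, w ≥ 0.
* **(2.4)** Let λ_M ∈ End(𝟏) be the class of the M-th power map of G_m. Then λ_{MM′} = λ_Mλ_{M′}, and λ_M acts on MGL as M.

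For a henselian pair, points of smooth affine schemes lift from the closed subscheme (Elkik), and proper base change holds for torsion étale sheaves (Gabber).

## 3. Two lemmas on relative curves

Let S be affine, x: C → A¹_S separated, étale and of finite type, and s a section of C → S with x∘s = 0. After shrinking C around s(S), we assume that x⁻¹(0) = s(S) and that the fibres of C → S are connected (EGA IV, 15.6.5).

**Lemma 3.1.** C is open in a projective S-scheme C̄ on which O(s) is ample.

*Proof.* By Zariski's main theorem, C is open in a scheme C′ finite over P¹_S. The maps H¹(C′,O((d−1)s)) → H¹(C′,O(ds)) are surjections of finite modules, so they are bijective for large d. Sections of O(ds) on s(S) then lift to C′, and O(ds) is globally generated.

Let C′ → C̄ be the Stein factorization of the resulting morphism. The bundle O(s) has positive degree on the closure of each fibre of C. Hence the points of C are isolated in the fibres of C′ → C̄, and C → C̄ is an open immersion. ∎

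Put ∂ = C̄∖C, with its reduced structure.

We use Voevodsky's framed classes. Let Z ⊂ C be closed and finite over S. Let σ be a function on an étale neighbourhood of Z that is invertible away from Z. It defines a map C/(C∖Z) → T. For π: C → S, the form dx identifies π_!T with Σ^∞C₊, so we obtain a map

⟨σ⟩: 𝟏_S → Σ^∞C₊.

The construction commutes with base change, with enlarging Z, and with shrinking C around Z. If x⁻¹(a) is a section, then ⟨x−a⟩ is that section. There are two further rules.

**(a)** ⟨σw^M⟩ ≡ ⟨σ⟩ modulo λ_M, and ⟨w^M⟩ = λ_M⟨w⟩.

Indeed, ⟨σ⟩ is obtained linearly, by a boundary map, from the stable class [σ] of σ as a G_m-valued function off Z. The assignment w ↦ [σw]−[σ] is a stable map out of (G_m,1). Precomposing it with the M-th power multiplies it by λ_M.

**(b)** If τ ∈ H⁰(C̄,O(ds)) equals 1 on ∂, then ⟨x^dτ⟩ = ⟨x^d⟩ = λ_d·s.

Indeed, the zero locus of (1−t)+tτ misses ∂. It is therefore proper and quasi-affine, hence finite, over S×A¹, and gives a homotopy.

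The first lemma is a form of Suslin's rigidity argument.

**Lemma 3.2.** Suppose (S,S₀) is a henselian pair and x is an isomorphism over S₀. For any section s₁ of C → S and any M prime to p, we have s ≡ s₁ modulo λ_M.

*Proof.* Take S₀ reduced and put a = x∘s₁. We may assume x⁻¹(a) = s₁(S). None of our shrinkings removes a point over S₀, so both sections survive.

The closure of A¹_{S₀} in C′ is P¹_{S₀}, because P¹_{S₀} is integrally closed in A¹_{S₀}. So there is a finite map (P¹_{S₀},∞) → (C̄,∂) inducing an isomorphism A¹_{S₀} ≅ C_{S₀}. Proper base change gives

H²_ét(C̄,∂;μ_M) ≅ H²_ét(P¹_{S₀},∞;μ_M).

Let Pic(C̄,∂) denote line bundles trivialized on ∂. The class O(s−s₁) becomes trivial on (P¹_{S₀},∞), with generator (x−a)/x. By the Kummer sequence, O(s−s₁) = 𝓜^M in Pic(C̄,∂).

Since Pic(P¹_{S₀},∞) is torsion-free, 𝓜 is trivial there too. Trivializations normalized at ∞ are unique. Thus the μ_M-torsor on C of generators m of 𝓜 with m^M = (x−a)/x is trivial over S₀.

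For large e, choose a section ρ of 𝓜(es) extending the trivialization on ∂. Put d = Me+1 and regard τ = ρ^M as a section of O(ds−s₁) ⊂ O(ds). The zero locus Z of x^dτ is finite over S. By henselianity the torsor is trivial on Z, hence on an étale neighbourhood of Z. There we can write ρ = wx^{−e}m, so x^dτ = (x−a)w^M. Rules (a) and (b) give

s ≡ ⟨x·(x^e)^M⟩ = ⟨x^dτ⟩ ≡ s₁. ∎

The second lemma is a global form of Quillen's trick.

**Lemma 3.3.** Let U be smooth and affine over a field k, and let U → A¹_P be quasi-finite, with P of finite type over k. Every γ ∈ F^{i,n}(U) with i > n vanishes outside a closed subset that is quasi-finite over P.

*Proof.* Embed U in A^r. Choose an affine étale neighbourhood Y of U in A^r with a retraction Y → U, and pull γ back to Y. By (2.1), it vanishes outside the preimage of a hypersurface of A^r. After a polynomial change of coordinates, this hypersurface is finite over A^{r−1}.

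Put C = U×_{A^{r−1}}Y, with its diagonal section s, and let x be the difference of the last coordinates. Shrink C as above. We obtain a class γ_C with s*γ_C = γ, vanishing outside a closed set W ⊂ C that is quasi-finite over U.

Choose d large and prime to N. Choose sections τ_ν of O(ds) that vanish on ∂ and generate O(ds) on C. Let t be the coordinate of A¹_P, and consider

τ = 1 + Σ c_ν(t)τ_ν, with c_ν ∈ k[t] of degree at most e = dim P.

On any curve Γ in a geometric fibre of W → P, the function t is nonconstant and some τ_ν is nonzero. So τ|_Γ = 0 is a condition of codimension at least e+1 on the coefficients. Each fibre contains finitely many curves. Hence W∩{τ=0} is quasi-finite over P for a dense open set of coefficients.

Suppose this open set has a k-point. The image Z of W∩{τ=0} in U is closed and quasi-finite over P. Over U∖Z, the map ⟨x^dτ⟩ = λ_d s factors through C∖W. Thus dγ = 0 there, and so γ = 0 there.

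If k is finite, first pass to a large finite extension of degree prime to N. Then take the image of Z and apply the transfer. ∎

## 4. An Oka principle for cobordism

### 4.1. Elementary simplices

Let Q_{2j} be the quadric Σ_{ν=1}^j a_νb_ν = z(1−z), pointed at the origin. It is motivically equivalent to T^j [ADF]. Write **Q = Q₂**.

Let j ≥ 3, G = SO_{2j+1}, and let El(R) ⊂ G(R) be the elementary subgroup. We use three results.

* Q_{2j} = G/SO_{2j}, and the quotient map is Zariski-locally trivial [As].
* For R smooth over V, Zariski-locally trivial SO_{2j}-torsors over R[t₁,…,t_m] are extended from R [GL].
* For such R, G(R[t₁,…,t_m]) = El(R[t₁,…,t_m])·G(R) [St, Theorem 1.5].

For any V-algebra R, define simplicial sets

Sing(R) = Q_{2j}(R[Δ^•]) ⊃ Sing^e(R) = El(R[Δ^•])·Q_{2j}(R).

The three results show that **Sing^e(R) = Sing(R) when R is a filtered colimit of smooth V-algebras**.

An affine Nisnevich square consists of a ring R, a localization R₁ = R[1/g], an étale R-algebra R₂ with R/g ≅ R₂/g, and R₁₂ = R₂[1/g].

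**Lemma 4.1.** For every such square, Sing^e(R₁) ×_{Sing^e(R₁₂)} Sing^e(R₂) is also the homotopy fibre product.

*Proof.* First, El(R₁₂) = El(R₂)El(R₁), where we take images. Given γ ∈ El(R₁) and a root α, the dilation lemma [St, Lemma 2.3] gives k such that γx_α(g^kc′)γ⁻¹ comes from El(R₂) for all c′ ∈ R₂. Since R₁₂ = g^kR₂ + R₁, the product set is stable under right multiplication by root elements. This proves the factorization.

Next, let a simplicial group Γ act on a simplicial set K, with K/Γ constant. Every equivariant map to K is a fibre bundle, since over an orbit it becomes a product after pullback to Γ. Its base changes are therefore homotopy base changes.

Put Γ_i = El(R_i[Δ^•]) and K_i = Sing^e(R_i). The quotient K_i/Γ_i is constant. Apply the observation to Γ₁₂×K₁₂ → K₁₂×K₁₂, (γ,q) ↦ (γq,q). It shows that

P = {(q₁,q₂,γ) ∈ K₁×K₂×Γ₁₂ : q₁ = γq₂}

is a homotopy pullback. So the homotopy fibre of P → Γ₁₂ over 1 is the homotopy fibre product of the K_i. This projection is equivariant for Γ₁×Γ₂, which acts transitively on Γ₁₂. Its homotopy fibre is thus its strict fibre. ∎

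It follows that Sing satisfies affine Nisnevich excision on smooth V-schemes. By [AHW], it is the motivic localization of Q_{2j} on smooth affine schemes. The same observation applies to evaluation at the base point, Sing(O(Q_{2j})) → Sing(V). Hence every pointed motivic self-map of Q_{2j} is represented by a pointed morphism of schemes.

### 4.2. The comparison

Let B be smooth and affine over V, and let ι: X → B be a closed immersion. We work with presheaves on smooth affine B-schemes Y. Put Y₀ = Y×_B X, and let Y^h be the henselization of Y along Y₀. For a presheaf P, put P^h(Y) = P(Y^h), meaning the colimit over étale neighbourhoods.

Write ΩP(Y) for the fibre of P(Y×Q) → P(Y). There is a natural map (ΩP)^h → Ω(P^h), so (−)^h acts on Q-prespectra. For 𝔼 ∈ SH(V), define the spectrum

Θ_X(𝔼) = colim_k Ω^k((𝔼∧T^k)^h)(B).

Restriction to X gives a map Θ_X(𝔼) → 𝔼(X).

**Theorem 4.2.** For n ≥ 0, the map Θ_X(F∧T^n) → (F∧T^n)(X) is bijective on π_m for m ≥ 2.

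*Proof.* Let E be the fibre of λ_N: 𝟏 → 𝟏, with spaces E_j = Ω^∞(E∧T^j). Put

M_n = colim_k Ω^k(E_{n+k}^h).

Steps 1–4 identify M with ι_*ι*E. Step 5 passes to MGL.

*Step 1. The presheaf of spectra (E∧T^j)^h is A¹-invariant.*

Let β be a class on an étale neighbourhood Y′ of Y₀×A¹ in Y×A¹. Put S = (Y×A¹)^h and C = Y′×_Y S. Lift the zero section and the tautological section of A¹_S to C. The homotopy groups of E∧T^j are killed by λ_N² = λ_{N²}. By Lemma 3.2, the two sections pull β back to the same class. One pullback is β|_S, and the other comes from Y^h. This proves surjectivity. The zero section gives injectivity.

*Step 2. Reduction to quadrics.*

Let W_j be the fibre of λ_N acting on the first factor of the motivic space T^j, with W₀ = ∗. The prespectrum W has spectrification E.

For any prespectrum P, write (RP)_j = ΩP_{j+1}. In the sequence

P^h → (RP)^h → R(P^h) → R((RP)^h),

both consecutive composites are stabilization maps. So the first arrow becomes an equivalence after spectrification of presheaves. Since E = colim R^kW, we obtain

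M_n ≃ colim_k Ω^k(W_{n+k}^h). (4.1)

*Step 3. M_n satisfies affine Nisnevich excision.*

For j ≥ 3, represent λ_N by a pointed morphism λ: Q_{2j} → Q_{2j}. Consider the restriction map

ρ: Sing(Y^h) → Sing(Y₀).

Its image is Sing^e(Y₀), because points and elementary matrices lift and Sing(Y^h) = Sing^e(Y^h). In particular, λ preserves Sing^e(Y₀). Let W_j^e(Y) and W_j^0(Y) be the homotopy fibres of λ on Sing^e(Y₀) and Sing(Y₀).

We claim that ρ is the A¹-localization of presheaves. The functor (−)^h preserves colimits and A¹-homotopies, so Q_{2j}^h → Sing^h is an A¹-equivalence. Moreover,

Q_{2j}((Y×Δ^•)^h) → Q_{2j}(Y₀×Δ^•)

is a trivial Kan fibration. Indeed, a lifting problem gives a map to Q_{2j} from the union of the boundary and Y₀×Δ^m in (Y×Δ^m)^h, and Elkik's theorem extends it. This proves the claim.

Therefore the map from Sing^h to Ω^∞ of the A¹-localization of the presheaf of spectra (T^j)^h factors through ρ, compatibly with λ. Take fibres of λ and use Step 1. The natural map W_j^h → E_j^h then factors as

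W_j^h → W_j^e → W_j^0 → E_j^h.

Now evaluate on an affine Nisnevich square. By Lemma 4.1, the inclusion of squares Sing^e(−₀) → Sing(−₀) factors through a homotopy cartesian square: replace the initial vertex of the first square by the strict fibre product. This factorization commutes with λ and is natural in the square, so it also commutes with products with Q^k and their base-point inclusions. Hence each map of squares

Ω^kW_{n+k}^h → Ω^kE_{n+k}^h (n+k ≥ 3)

factors through a homotopy cartesian square.

By (4.1), the colimit of these maps is an equivalence. Consider the map from the initial vertex of the colimit square to its homotopy fibre product. A lifting problem for S^{r−1} → D^r against this map is defined at a finite stage of the left-hand system. It factors through a cartesian square and so has a solution. Thus the colimit square is cartesian.

*Step 4. M ≃ ι_*ι*E.*

We have M_n(∅) = ∗, so Steps 1 and 3 show that M is a motivic Ω-spectrum. It is therefore the motivic localization of E^h.

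Put U = B∖X. The natural map (B/U)∧E_j → E_j^h is an equivalence on Nisnevich stalks. At points over X both stalks are the stalk of E_j, and at other points both are contractible. The localization theorem now gives M ≃ (B/U)∧E ≃ ι_*ι*E, compatibly with restriction to X.

*Step 5. Cell induction.*

Let Φ(𝔼) be the fibre of Θ_X(𝔼) → 𝔼(X). The functor Φ is exact and preserves filtered colimits. Step 4 gives π_mΦ(E∧T^n) = 0 for all m,n ≥ 0. This vanishing is preserved by extensions and filtered colimits. By (2.3) and (2.4), it holds for

E∧MGL∧T^n = Σ⁻¹F∧T^n.

So π_mΦ(F∧T^n) = 0 for m ≥ 1, which proves the theorem. ∎

## 5. Removing the suspensions

Identify Q = {ab = z(1−z)} with Q̄∖Δ, where Q̄ = P¹×P¹ and Δ is the diagonal. The line D = {a=0, z=1} is a fibre of a projection Q → P¹. It has coordinate b, and Q∖D ≅ A². The Thom class ũ of D, with supports in D, lifts the suspension class u ∈ MGL^{2,1}(Q).

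Let L ∈ Pic(Q̄,Δ) be O(1,−1) with a trivialization on Δ. It has degree ±1 on the closure of D.

Throughout this section, X = Spec R is of finite type over V, and f ∈ R satisfies:

**(∗)** p ∈ fR, and X_f is smooth over Q or F_p.

The subscript 0 means the locus f = 0. Henselizations and the completion R̂ are taken along f. A line bundle on a compactification, trivialized on the boundary, has a first Chern class in cohomology with proper supports MGL_c^{2,1}.

**Lemma 5.1.** Let Z be affine of finite type over X. Suppose that (Z₀)_red = (X₀×Q)_red and that Z_f is quasi-finite over A¹_{X_f}. Then for some r there is a class ξ ∈ MGL_c^{2,1}(Z_{R̂}/R̂) restricting to c₁(L^{p^r}) over every point of X₀.

*Proof.* Compactify Z_f by a scheme finite over P¹_{X_f}, glue this to Z, and take a Nagata compactification Z̄ over X. The fibres of Z̄_f have dimension at most one.

Let M be the reduced closure of Z₀. After blowing up Z̄ in a centre contained in M∖Z₀, we may assume that the map from (Z₀)_red to Q extends to M → Q̄. Let ∂ = Z̄∖Z, with ideal 𝓘.

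The pullback of L to M is trivialized on (M∩∂)_red. Since M has characteristic p, Frobenius trivializes a p-power of it on M∩∂. This gives an element of

Pic(M, M∩∂) = Pic(M∪∂, ∂).

Let Z^{(s)} ⊂ Z̄ be defined by f^s𝓘. The ideal of M∪∂ in Z^{(s)} is nilpotent and killed by p^s. The successive obstructions to lifting are therefore killed by powers of p. So for any fixed s, a further p-power of our element lifts to Pic(Z^{(s)},∂).

For large s no further powers are needed, by an argument of Elkik's type. Choose s₀ such that 𝓖 = f^{s₀}𝓘 has no f-torsion. The finite R-modules H²(Z̄,𝓖) and H³(Z̄,𝓖) vanish after inverting f. Hence a single power f^c kills H²(Z̄,𝓖/f^e𝓖) for all e.

Take s > s₀+2c. The obstruction to lifting a class from level s to level 2s−c lies in H²(f^s𝓘/f^{2s−c}𝓘). Its image in H²(f^{s−c}𝓘/f^{2s−2c}𝓘) is zero, because this map is multiplication by f^c on H²(𝓖/f^{s−c}𝓖). So the reduction of the class to level s−c lifts to level 2s−2c > s.

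Iterating gives a formal line bundle trivialized on the boundary. Grothendieck's existence theorem algebraizes it over R̂. Let ξ be its first Chern class. ∎

**Proposition 5.2.** Let α ∈ F^{i,n}(X) with i > n. If u×α vanishes on (X×Q)^h, then α vanishes on X^h.

*Proof.* Choose an affine étale neighbourhood Y of X₀×Q on which u×α vanishes. Let D_Y be the preimage of D. Then ũα, with supports in D_Y, is the boundary of a class γ ∈ F^{i+1,n+1}(Y∖D_Y).

The map (a,b): Q → A² is finite. Apply Lemma 3.3 to the smooth affine scheme Y_f∖D_Y, with P = A¹_{X_f} given by b and with t = a. The class γ vanishes there outside a closed set Z° that is quasi-finite over P. Put

Z = Y₀ ∪ D_Y ∪ Z°.

This set is closed in Y and satisfies the hypotheses of Lemma 5.1. Since γ vanishes on Y∖Z, the class ũα is zero with supports in Z.

Base change to S = Spec R̂ and let q: Z_S → S be the projection. Since Y is smooth of relative dimension two, duality gives

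F_Z^{i+2,n+1}(Y_S) = Hom(q_!𝟏, Σ^{i−2,n−1}F).

We can thus pair with the class ξ of Lemma 5.1, and obtain

0 = (ũα, ξ) = (ũ, ξ)·α in F^{i,n}(S).

The element (ũ,ξ) ∈ MGL^{0,0}(S) has value ±p^r at each point of X₀. Every connected component of S meets X₀, so this element acts invertibly by (2.2). Hence α vanishes over R̂.

By Artin–Popescu approximation, every finitely presented R^h-algebra mapping to R̂ has a section over R^h. Continuity shows that α vanishes over R^h. ∎

**Corollary 5.3.** Let α ∈ F^{i,n}(X) with n < i ≤ 2n−2. If α vanishes on X₀, it vanishes on X^h.

*Proof.* Embed X in a smooth affine V-scheme B. By Theorem 4.2 for X, α lifts to π_{2n−i}Θ_X(F∧T^n). By Theorem 4.2 for X₀, the image of this lift in π_{2n−i}Θ_{X₀}(F∧T^n) is zero.

Restricting from B to X, we find that u^{×k}×α vanishes on (X×Q^k)^h for some k. Each X×Q^r satisfies (∗), and i+2r > n+r. Apply Proposition 5.2 k times. ∎

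**Proof of Theorem C(1).** We may take X affine and reduced. Suppose f vanishes at the given point and satisfies (∗). Applying Corollary 5.3 to étale neighbourhoods of the point shows that F^{i,n}(A) → F^{i,n}(A/f) is injective.

First let X have characteristic p, and induct on dim A. Dimension zero is (2.1). In positive dimension, choose a nonzerodivisor f that vanishes at the point and on the singular locus. For general X, take f = p and apply the characteristic p case. ∎

## 6. Absolute purity for motivic cohomology

Fix a prime ℓ ≠ p and let H = HZ₍ℓ₎ be Spitzweck's spectrum. We use the following from [Sp].

* H is oriented and stable under base change, and over fields it is the usual motivic cohomology spectrum.
* H satisfies purity for the closed point of a discrete valuation ring.
* H = MGL₍ℓ₎/(x₁,x₂,…), where x_w has bidegree (2w,w).

Let a: X → Spec V be quasi-projective with X regular, of virtual relative dimension δ. Put ω_X = T^{−δ}∧a^!H. The fundamental class is a map η_X: H_X → ω_X, compatible with composition [DJK]. Call X *pure* if η_X is invertible. The following proof adapts Gabber's strategy for étale cohomology.

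**Proposition 6.1.** Every such X is pure.

*Proof.* Purity is étale-local, and smooth schemes over pure schemes are pure. By Spitzweck's theorem, Spec F_p and the spectra of discrete valuation rings quasi-finite over V are pure.

*Descent.* Let g: X′ → X be projective and generically finite of degree prime to ℓ, with X′ pure. Pullback and Gysin maps give morphisms of arrows η_X → g_*η_{X′} → η_X. On source and target the composite is multiplication by g_*(1), which is invertible by (2.2). So X is pure.

*Blow-ups.* Let g: X̃ → X blow up a regular subscheme i: Z → X of codimension two, with X and Z pure. We claim that g_*η_{X̃} is invertible. The exceptional divisor q: E → Z is pure.

Put K = T⁻¹∧i_*H_Z. Pullback to E followed by the Gysin map gives K → g_*H. By cdh descent, the projective bundle formula and the self-intersection formula, H_X⊕K → g_*H is invertible.

By base change, the fibre of g_*ω_{X̃} → ω_X is i_* of the fibre of the trace T⁻¹∧q_*ω_E → T⁻²∧ω_Z. Since E and Z are pure, g_*η maps K isomorphically onto this fibre. The composite H_X → g_*ω_{X̃} → ω_X is g_*(1)·η_X, which is invertible. This proves the claim.

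*Monomial schemes.* Let V′ be a discrete valuation ring quasi-finite over V, with uniformizer π. For nonzero a ∈ ℕ^r, consider the regular scheme

X(a) = Spec V′[t₁,…,t_r]/(t₁^{a₁}⋯t_r^{a_r} − π).

We prove that X(a) is pure by induction on r, and then on Σa_i. The cases where r = 1 or some a_i = 0 are immediate. So assume r ≥ 2 and all a_i > 0.

On the locus t_r ≠ 0, adjoining an a₁-th root of t_r gives X(a₁,…,a_{r−1})×G_m. This cover is a composite of an étale cover and a finite cover of p-power degree between regular schemes. By descent, the locus is pure. By symmetry, X(a) is pure away from the origin. This holds for every a ∈ ℕ^r∖0.

Assume a₁ ≥ a₂. The scheme X(a₁−a₂,a₂,…,a_r) is pure by induction. Blow up {t₁=t₂=0}, which is an affine space over a finite field. The two charts are monomial schemes in r variables, and one of them is X(a). The cone of η on the blow-up is supported on at most two closed points and has zero direct image. It therefore vanishes.

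*General case.* Take X integral. By Gabber's theorem [IT, Theorems 2.1 and 2.4], X has a projective alteration of degree prime to ℓ that is either smooth over a finite field, or étale-locally isomorphic to open subschemes of smooth V′-schemes and of schemes X(a). Descent completes the proof. ∎

Consequently, cohomology with supports in a point y of codimension c is H^{i−2c,n−c}(k(y)). By continuity, the same holds on henselizations.

## 7. Proof of Theorem C(2)

Let A be as in Theorem C and regular, with dimension d and residue field k.

**Lemma 7.1.** H^{i,n}(A) = 0 if i > 2n, or if i = 2n > 0.

*Proof.* The first case follows from purity and the coniveau spectral sequence. These also show that H^{2n,n}(A) is generated by classes of codimension n subvarieties. By Gabber's alterations, it suffices to prove that g_*(1) = 0 for every projective local complete intersection morphism g: Z → Spec A of virtual relative dimension −n.

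We use the blow-up construction of Panin–Pimenov, as developed in [Tu, Lemma 2.1]. Induct on the dimension δ of the closed fibre of Z. If that fibre is empty, so is Z.

Embed Z in P^r_A with codimension c = r+n. Let β be the blow-up along Z, with exceptional divisor E. Choose e such that 𝓛 = O(e)(−E) is ample. By purity, β_*(E^j) = 0 for 0 < j < c, since this class is supported in codimension c. Also c₁(O(1))^c = 0. The projective bundle formula on E gives

β_*(c₁(𝓛)^c) = −[Z].

The closed fibre of the blow-up has dimension at most max(r, δ+c−1). Cut it successively by c sections of large powers of 𝓛, with exponents prime to ℓ. Choose each section to avoid the associated points of the preceding scheme and the generic points of its closed fibre.

The result is a projective local complete intersection of virtual relative dimension −n, whose closed fibre has dimension less than δ. Its class in H^{2n,n}(A) is a unit multiple of g_*(1). ∎

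For an étale sheaf 𝓕, filter RΓ_ét(A,𝓕) by codimension of support. Let Dec_n𝓕 be its truncation in the sense of Deligne's décalage: the filtered complex with graded pieces τ_{≤n+a}gr^a. There are exact triangles

Dec_{n−1}𝓕 → Dec_n𝓕 → C(A,𝓕,n)[−n]. (7.1)

The map H^i(Dec_n𝓕) → H^i_ét(A,𝓕) is bijective for i ≤ n and injective for i = n+1. Étale realization respects Gysin maps. So Proposition 6.1 and the Rost–Voevodsky theorem, applied to the graded pieces, give

(HZ/ℓ^ν)^{i,n}(A) ≅ H^i(Dec_n μ_{ℓ^ν}^{⊗n}). (7.2)

Put G_m(n) = π_m(MGL₍ℓ₎∧T^n)(A).

*A connectivity bound.* Over a base of dimension d, A¹-localization lowers the connectivity of Nisnevich sheaves of spectra by at most d [Dr]. Apply this to T^{n+r} = Σ^{n+r}G_m^{∧(n+r)}, and use that (P¹)^r_A has Nisnevich cohomological dimension at most d+r. Letting r grow, we see that T^n(A) is (n−2d)-connective. By (2.3), G_m(n) = 0 for m < n−2d.

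*G_m(n) = 0 for m ≤ 0 and n ≥ 1.* The cofibre of MGL₍ℓ₎ → H is a filtered colimit of finite extensions of the spectra Σ^jT^w∧MGL₍ℓ₎ with j,w ≥ 1. If the assertion fails, the connectivity bound lets us choose a counterexample with m minimal and then n maximal. All the groups G_{m+1−j}(n+w) then vanish. So G_m(n) injects into H^{2n−m,n}(A), which is zero by Lemma 7.1. This is a contradiction.

*G₁(n) = 0 for n ≥ 3.* Theorem C(1), with i = 2n−2 and N = ℓ, shows that G₁(n) is torsion-free. Rationally, MGL is a sum of spectra T^w∧HQ with w ≥ 0 [NSØ]. So G₁(n)⊗Q is a sum of Adams eigenspaces of K₁(A)_Q of weight at least n [CD]. These vanish, because K₁(A) = A^× has weight one.

Together with Theorem C(1), these facts give (MGL/ℓ)^{i,n}(A) = 0 for all i > n ≥ 3. The description of the cofibre of MGL₍ℓ₎ → H gives the same vanishing for H/ℓ.

For n ≤ 2, purity and Lemma 7.1 leave only (i,n) = (3,2). By (7.2), this group injects into H³_ét(A,μ_ℓ^{⊗2}) = H³_ét(k,μ_ℓ^{⊗2}). The injection factors through (H/ℓ)^{3,2}(k) = 0.

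Dévissage in N completes the proof. ∎

## 8. Proofs of Theorems A and B

### 8.1. Theorem A for the rings of §7

We may assume that N is a power of ℓ. Say that a sheaf 𝓕 has property Pₙ if H^i(Dec_n𝓕) = 0 for all i > n. By (7.1), Theorem A follows if μ_N^{⊗j} has Pₙ for every n.

By Theorem C(2) and (7.2), Q_ℓ/Z_ℓ(n) has Pₙ. Finite étale A-algebras are products of rings of the same kind as A. So P⊗Q_ℓ/Z_ℓ(n) has Pₙ whenever P is a direct summand of a permutation lattice.

Let 𝓕 = μ_N^{⊗j}. The monodromy group of 𝓕(−n) is cyclic, because A is henselian of residue characteristic p. Choose a surjection P₀ → 𝓕(−n) from a permutation lattice that is surjective on the invariants of every subgroup. Its kernel P₁ is coflasque. By the Endo–Miyata theorem, a coflasque lattice for a cyclic group is a summand of a permutation lattice [CS, Proposition 2]. We obtain an exact sequence

0 → 𝓕 → 𝓕₁ → 𝓕₀ → 0, where 𝓕_i = P_i⊗Q_ℓ/Z_ℓ(n).

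For every field K over A and every a, the map

H^{n−a}(K,𝓕₁(−a)) → H^{n−a}(K,𝓕₀(−a))

is surjective. Indeed, its cokernel has finite exponent, and its target is divisible by the norm residue theorem. Hence Dec_n𝓕 → Dec_n𝓕₁ → Dec_n𝓕₀ is an exact triangle. Taking K = k and a = 0 shows that its second map is surjective on H^n. So 𝓕 has Pₙ.

### 8.2. Theorem A in general

We use Panin's limit argument in the Nisnevich setting of [Sk]. On a regular scheme X, the terms of C(−,𝓕,b) are sums of direct images from points. They are Nisnevich-acyclic, and the stalks of the complex are the complexes of the henselian local rings; the proofs of [Sk, Lemmas 2.3–2.5] apply unchanged. So if Theorem A holds for these local rings, then

H^a(C(X,𝓕,b)) = H^a_Nis(X,𝓗^b). (8.1)

By §8.1 and the equicharacteristic case, (8.1) holds for regular schemes of finite type over V. It also holds for their Noetherian limits along affine étale maps.

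Now induct on dim A. We may assume that A has mixed characteristic (0,p). By [Po], every regular local ring is a filtered colimit of regular local rings essentially of finite type over Z. After henselizing, A = colim A_ν with each A_ν as in §7.

Choose a regular parameter f of A. We may assume it comes from every A_ν, where it is again a regular parameter. There is an exact sequence

0 → C(A/f,𝓕(−1),b−1)[−1] → C(A,𝓕,b) → C(A[1/f],𝓕,b) → 0, (8.2)

and likewise for A_ν. By §8.1, the complex of A_ν[1/f] is therefore exact in positive degrees.

By induction, (8.1) holds for A[1/f]. Nisnevich cohomology of 𝓗^b commutes with the colimit, whether or not the transition maps are flat. So C(A[1/f],𝓕,b) is exact in positive degrees. Applying the induction hypothesis to A/f in (8.2), we get H^a(C(A,𝓕,b)) = 0 for a ≥ 2.

The coniveau spectral sequence now reduces to exact sequences

0 → H¹(C(A,𝓕,b−1)) → H^b_ét(A,𝓕) → H⁰(C(A,𝓕,b)) → 0.

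A generically trivial class on A comes from a generically trivial class on some A_ν, and so it is zero. Thus the left-hand term vanishes for every b. This proves Theorem A. ∎

### 8.3. Theorem B

The equicharacteristic case is [BGPW]. Let A be as in §7, with p odd. Then −1 is a sum of squares in A. The residue fields of Spec A are thus nonreal and of bounded transcendence degree over their prime fields, so their 2-cohomological dimensions are bounded.

As in [Ja], filter the Gersten–Witt complex by powers of the fundamental ideal. By the Milnor conjecture, this filtration is finite. Its graded pieces are the complexes C(A,Z/2,b); the differentials are compared in [Gi, JSS]. By Theorem A, the Gersten–Witt complex is exact in positive degrees. The Balmer–Walter spectral sequence [BW] identifies its zeroth cohomology with W(A).

For general A, repeat the induction of §8.2. The Gersten–Witt complex has the same sheaf properties and localization sequence, and W commutes with filtered colimits. So its cohomology vanishes in degrees at least two. The Balmer–Walter spectral sequence then identifies H⁰ with W(A) and H¹ with W¹(A). The latter group vanishes for local rings [BW]. ∎
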